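\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarkx}{Remark}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}

\title{Non-uniqueness of the Ricci Flow through Singularities in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ricci flow of circle-bundle ansatz metrics on $S^2$-bundles over $S^2$, without the K\"ahler condition. We construct a smooth metric of positive scalar curvature on $S^2\times S^2$, and one on $\CP^2\#\overline{\CP}{}^2$, whose Ricci flow has two different continuations past its first singular time. At that time two embedded spheres collapse to points. In the first continuation the spheres reappear and the flow proceeds on the original manifold. In the second they do not, and the flow proceeds on the orbifold $S^4/\Z_k$.

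Both continuations have positive scalar curvature and entropy bounded below. The first is a limit of smooth Ricci flows whose initial metrics converge to the given one. The second is a limit of Ricci flows with surgery as the surgery scale tends to zero. Hence the uniqueness and stability theory of three-dimensional singular Ricci flows does not extend to dimension four.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A Ricci flow on a closed manifold is determined by its initial metric up to the first singular time. Perelman \cite{P1,P2} proposed that it has a canonical continuation, obtained from flows with surgery by letting the surgery scale tend to zero. In dimension three this is now a theorem. Kleiner--Lott \cite{KL} constructed the continuation. Bamler--Kleiner \cite{BK} proved that it is unique, depends continuously on the initial metric, and is the limit of the flows with surgery. Haslhofer \cite{Has} extended uniqueness to higher dimensions under positive isotropic curvature. In contrast, Angenent--Knopf \cite{AK} found complete noncompact flows in dimensions five to nine with many continuations.

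Dimension four lies between these results. For K\"ahler surfaces the picture is rigid. Finite-time singularities are of Type I \cite{CHM,CCHZ,XZ}, and the non-collapsed ones contract $(-1)$-curves in a canonical way \cite{SW,CHL}. In all dimensions, Fong--Tran \cite{FT1,FT2} proved the Type I property and classified the singularity models for K\"ahler metrics of the \emph{circle-bundle ansatz}. They also showed that the Ricci flow preserves this ansatz with no K\"ahler condition. Non-K\"ahler flows of this form in dimension four were studied by Isenberg--Knopf--\v{S}e\v{s}um \cite{IKS} and by Appleton \cite{A2}, who showed that on a noncompact manifold a sphere of any self-intersection $-k\le-2$ can collapse. See \cite{KO} for recent work on the case $k=1$.

A general four-dimensional flow can form necks $\R\times S^3/\Gamma$. Surgery on such a neck produces an orbifold \cite{Ham,CTZ}, so orbifolds are part of the expected theory of flows through singularities \cite{Bam,BC}. To our knowledge it has been open whether a smooth closed four-manifold can have two such flows. Feldman--Ilmanen--Knopf \cite{FIK} observed that the flat cone $\mathbb{C}^2/\Z_k$, $k\ge3$, can either remain static or open into an expanding soliton. There the initial metric is already singular. Moreover the infimum of the scalar curvature of the expander is a negative multiple of $1/t$, so it is ruled out by the lower scalar curvature bound that every flow from smooth closed data obeys.

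\subsection{Non-uniqueness}
Fix $k\ge 3$ and let $M$ be the Hirzebruch surface $\mathbb{P}(\mathcal{O}\oplus\mathcal{O}(k))\to\CP^1$. It is diffeomorphic to $S^2\times S^2$ for even $k$ and to $\CP^2\#\overline{\CP}{}^2$ for odd $k$. Let $\Sigma_\pm$ be its two sections of self-intersection $\pm k$.

\begin{thmA}[two continuations; \S\ref{sec:completion}]
There is a smooth metric $g_0$ on $M$ with positive scalar curvature whose Ricci flow $g(t)$ becomes singular at a time $T<2$ and has the following properties.
\begin{enumerate}
\item[(i)] As $t\nearrow T$, $g(t)$ converges smoothly to a metric $g(T)$ on an open set $\Omega\cong(0,1)\times S^3/\Z_k$. It converges in the Gromov--Hausdorff sense to the completion $X$ of $(\Omega,g(T))$, which is homeomorphic to $S^4/\Z_k$. The spheres $\Sigma_\pm$ collapse to the two points of $X\setminus\Omega$.
\item[(ii)] There are smooth Ricci flows $g^+(t)$ on $M$ and $g^-(t)$ on the orbifold $S^4/\Z_k$, $t\in(T,2]$. As $t\searrow T$, each converges to $X$ in the Gromov--Hausdorff sense, and smoothly to $g(T)$ on an open subset identified with $\Omega$.
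\item[(iii)] Along both flows the scalar curvature is positive and Perelman's entropy $\nu$ is uniformly bounded below.
\end{enumerate}
\end{thmA}

The two continuations have second Betti numbers $2$ and $0$. By (iii), neither is excluded by the scalar curvature or entropy bounds of the smooth theory. Products with flat tori give closed examples of non-uniqueness in every higher dimension.

\subsection{Instability}
Each continuation arises from one of the two natural ways of approximating a singular flow.

\begin{thmB}[both are limits; \S\ref{sec:completion}]
The flows in Theorem A can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] There are metrics on $M$ converging to $g_0$ in $C^\infty$ whose Ricci flows are smooth on $[0,2]$. These flows converge to $g(t)$ for $t<T$ and to $g^+(t)$ for $t>T$.
\item[(ii)] There are Ricci flows with surgery starting from $g_0$, each with a single surgery time $t_i\nearrow T$, which converge to $g^-(t)$ for $t>T$. The surgery cuts two necks, discards the two ends, and glues in standard caps modulo $\Z_k$. The radii of the necks tend to zero, and after rescaling the necks converge smoothly to the round $\R\times S^3/\Z_k$.
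\end{enumerate}
For $t>T$ the convergence is smooth modulo diffeomorphisms.
\end{thmB}

The following consequence is immediate, and does not depend on any definition of weak solution.

\begin{corC}
Fix $t\in(T,2]$. Let $\mathcal F$ assign a compact metric space to each metric on $M$ near $g_0$, and suppose it gives the time-$t$ slice of the Ricci flow whenever that flow is smooth on $[0,t]$. Then either $\mathcal F$ is discontinuous at $g_0$, from the $C^\infty$ to the Gromov--Hausdorff topology, or $\mathcal F(g_0)$ is not homeomorphic to the limit of the flows with surgery in Theorem B.
\end{corC}

The singularity is a degenerate neckpinch, in which a cap containing $\Sigma_\pm$ reaches a neck just as the neck closes. In the rotationally symmetric case such singularities were found by Gu--Zhu \cite{GZ} and Angenent--Isenberg--Knopf \cite{AIK}, and continued by Carson \cite{Car}. We take from \cite{AIK} the cubic profile of the neck and the use of a shooting argument. In place of their barriers we use an improvement-of-flatness iteration, which needs very little information about the cap. See \cite{BL} for a general analysis of nearly cylindrical flows.

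The new phenomenon occurs after the singular time. If the cap arrives slightly early, the flow becomes monotone near $\Sigma_\pm$, and we show that it is then close to K\"ahler at all small scales. Along a K\"ahler--Ricci flow a sphere of self-intersection $-k\le-3$ grows linearly, by adjunction. This forces the sphere back to a definite size, however small it has become. A surgery removes the sphere, and nothing brings it back.

\begin{remarkx}
We expect the cap to be modelled on Appleton's steady soliton \cite{A1}, but we neither use nor prove this. We also do not know whether two different continuations can both be limits of smooth flows on $M$.
\end{remarkx}

\medskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} sets up the ansatz, the initial metrics and the curvature bound. Section \ref{sec:ordered} studies monotone regions and proves that the spheres regrow. Section \ref{sec:sing} constructs the singularity. Section \ref{sec:cont} constructs the two continuations and proves Theorems A and B. The evolution equations are derived in the Appendix.

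\section{Preliminaries}\label{sec:prelim}

\subsection{The ansatz and its closings}
Write the unit round metric of $S^3$ as $\eta\otimes\eta+\pi^*g_{FS}$, where $\pi$ is the Hopf map, and let $\Z_k$ act along the Hopf circles. On the product of an interval with $S^3/\Z_k$ we consider
\begin{equation}\label{eq:ansatz}
g=ds^2+a(s)^2\,\eta\otimes\eta+b(s)^2\,\pi^*g_{FS}.
\end{equation}
This is the ansatz of \cite{FT2} with the single base factor $\CP^1$. We call the level sets of $s$ \emph{orbits}. An end closes with a \emph{bolt} if $a$ is odd there with $|a_s|=k$, and $b$ is even and positive. It closes with a \emph{nut} if $a$ and $b$ are odd with $|a_s|=|b_s|=1$. Two bolts give $M$, and two nuts give $S^4/\Z_k$. A flow on $S^4/\Z_k$ is a $\Z_k$-invariant smooth flow on $S^4$.

All our metrics are symmetric under reflection in a middle orbit, the \emph{equator}. We work on the left half and call its end the \emph{tip}. Set
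\[
Q=\frac ab,\qquad w=\frac{b\,b_s}{a},\qquad S=a_s-\tfrac12Q^2w-2(1-Q^2).
\]
These quantities are scale invariant, and the K\"ahler condition is $w\equiv\pm1$. The function $S$ is a modification of Appleton's $a_s+2Q^2-2$ \cite{A2}. If the tip is a bolt, then $S=k-2$ there. If it is a nut, then $w=1$ and $S=\frac12$ there.

The components of the curvature tensor are constant multiples of
\begin{equation}\label{eq:curv}
\frac{a_{ss}}a,\qquad \frac{b_{ss}}b,\qquad \frac{Q^2-a_sw}{b^2},\qquad \frac{4-3Q^2-b_s^2}{b^2},\qquad \frac{a_s-Q^2w}{b^2}.
\end{equation}

\subsection{The flow equations}
Time derivatives are taken on a fixed orbit. Put
\[
\Box=\partial_t-\Delta,\qquad \cL=\Box+2\frac{a_s}a\,\partial_s,\qquad \cN=\Box-2\Big(\frac{a_s}a-2\frac{b_s}b\Big)\partial_s .
\]
The Ricci flow preserves \eqref{eq:ansatz} and satisfies
\begin{gather}
\Box a^2=-4Q^4-4a_s^2,\qquad \Box b^2=-8+4Q^2-4b_s^2,\qquad b^2\,\Box\log Q=4(1-Q^2),\label{eq:ab}\\
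b^2\cL a_s=2Q^2\big(4Q^2w-(3+w^2)a_s\big),\label{eq:as}\\
b^2\cN w=(1-w^2)(4a_s-2Q^2w)=4(1-w^2)\big(S+2(1-Q^2)\big),\label{eq:w}\\
b^2\cL S=Q^2\big(\kappa w-2(2-w)^2S\big),\qquad \kappa=Q^2(5-4w)+4(1-Q^2)(3-w).\label{eq:S}
\end{gather}
If the tip is a bolt, the second equation in \eqref{eq:ab} gives
\begin{equation}\label{eq:bolt}
\frac{d}{dt}\,b^2=4(kw-2)\qquad\text{at the tip}.
\end{equation}
For $w=1$ this is the affine law of \cite{FT2}. For either closing, integration over the left half gives
\begin{equation}\label{eq:area}
\frac{d}{dt}\int a\,ds\le-2\mathcal J,\qquad \mathcal J:=\int Q^3(1-w^2)\,\frac{ds}b .
\end{equation}

Near a bolt, $\cN$ is the radial heat operator of $\R^4$ plus a smooth drift. So the weak and strong maximum principles hold for $\cN$ up to the bolt. The next lemma is essentially contained in \cite{IKS}.

\begin{lemma}\label{lem:basic}
The set of inequalities
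\begin{equation}\label{eq:basic}
Q\le1,\qquad |w|\le1,\qquad |a_s|\le k
\end{equation}
is preserved. It implies $|b_s|\le1$, $\kappa\ge1$, $\mathcal J\ge 0$, and that $\max b$ decreases.
\end{lemma}

\begin{proof}
Apply the maximum principle to \eqref{eq:ab}, \eqref{eq:w} and \eqref{eq:as}, in that order. The coefficient $(4a_s-2Q^2w)/b^2$ is bounded on compact time intervals away from the nuts, and has the favorable sign near a nut. The right side of \eqref{eq:as} has the sign of $-a_s$ when $|a_s|>\frac43$.
\end{proof}

\subsection{Results used from the literature}
Besides Shi's local derivative estimates and standard parabolic estimates, we use four facts.
\begin{enumerate}
\item[(R1)] A Ricci flow on a closed manifold is non-collapsed at scales $\le1$ for $t\le2$. The constant depends only on the dimension and on bounds for the initial curvature and injectivity radius \cite{P1}.
\item[(R2)] A complete non-flat ancient Ricci flow on a surface, with bounded curvature and non-collapsed at all scales, is a shrinking round sphere or projective plane \cite[\S11]{P1}.
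\item[(R3)] For each $v>0$ there is $\epsilon>0$ with the following property. If a Ricci flow on a closed four-manifold has $|\Rm|\le r^{-2}$ on $B(x,r)$ and $\operatorname{Vol}B(x,r)\ge vr^4$ at time $t_0$, then $|\Rm|\le(\epsilon r)^{-2}$ on $B_t(x,\epsilon r)$ for $t_0\le t\le t_0+(\epsilon r)^2$, as long as the flow exists \cite{P1,Lu}.
\item[(R4)] If $R>0$, then $\nu$ is finite and nondecreasing \cite{P1}. A lower bound for $\nu$ is quantitatively equivalent to a Sobolev inequality $\|\phi\|_{L^4}^2\le C\int(|\nabla\phi|^2+R\phi^2)$ \cite{Ye,Zh}. On $S^4/\Z_k$ one works with invariant functions on $S^4$.
\end{enumerate}

\subsection{The initial metrics}\label{sec:initial}
Let $L$ be large, $\eps_0$ small and $p\in[-1,1]$. We define a metric $g_p$ on $M$, using an arclength coordinate $z$. Away from the bolts we take $a=b=r(z)$, as follows.
\begin{itemize}
\item For $|z|\le\eps_0^{-1/4}$, let $r^2=4+\eps_0\big(z^3+(p-6)z\big)$.
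\item To the right, let $r'$ increase to $\frac12$ over a bounded distance, with $0\le rr''\le\frac12$. Keep $r'=\frac12$ until $r=L$. Then let $r'$ decrease to $0$ at the equator, along a fixed concave profile dilated by $L$, with $r\le 2L$.
\item To the left, cut $r'$ off to zero over a unit interval, so that $r$ becomes a constant $b_0$ close to $2$.
\end{itemize}
We close the left end with a bolt by taking $b\equiv b_0$ and $a=b_0\,\alpha(s/b_0)$, where $s$ is the distance to the bolt. Here $\alpha$ is a fixed concave smoothing of $\min(ks,1)$, which differs from it only on an interval of length at most $\frac14$ around the corner. On that interval concavity gives $\alpha'\ge4(1-\alpha)$. Hence $\alpha'\ge2(1-\alpha^2)$ everywhere.

The scalar curvature is $6(1-r'^2-rr'')/r^2$ where $a=b=r$, and $-2a_{ss}/a+(8-2Q^2)/b_0^2$ on the cap. So it is positive, and \eqref{eq:basic} holds. We make these choices smoothly in $p$, with curvature, its derivatives and the injectivity radius bounded independently of $p,\eps_0,L$. Let $g_p(t)$ be the Ricci flow of $g_p$. All flows are considered for $t\le2$ only.

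Let $x_*$ be the orbit in the left half where initially $r=L/2$. The region from the tip to $x_*$ is called the \emph{arm}. Set
\[
F=\min(w,8S).
\]
We say that a metric is \emph{ordered} on a set if $F\ge0$ there. On such a set $a$ and $b$ are nondecreasing. Where $a=b=r$ we have $w=r'$ and $S=r'/2$. Thus $g_p$ is ordered on the part of the arm where $|z|\ge2$.

The flows after surgery will belong to the following class.

\begin{definition}
A \emph{capped flow} is a flow on $S^4/\Z_k$ that starts at a time $t_0\le\frac32$ from a metric \eqref{eq:ansatz} with these properties. It agrees with some $g_p(t_0)$ on the region where initially $r\ge L/4$. It satisfies \eqref{eq:basic}, and
\[
Q\ge\tfrac12,\qquad b\le2L,\qquad \int a\,ds\le C,\qquad |\nabla^l\Rm|\le C_l\,b^{-2-l}\quad(l\ge0).
\]
We only consider families in which these constants are uniform.
\end{definition}

The bound $Q\ge\frac12$ persists by \eqref{eq:ab}. Apply (R3) and Shi's estimates at a scale comparable to $L$. They allow us to fix $L$ so that, along every $g_p(t)$ and every capped flow,
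\begin{equation}\label{eq:bulb}
b\ge L/4\ \text{ between $x_*$ and the equator},\qquad F\ge\tfrac14\ \text{ on } x_*,
\end{equation}
and so that the distance from $x_*$ to the equator stays at least $1$.

\subsection{The curvature bound}
The following blow-up argument is adapted from \cite{A2,FT1}.

\begin{lemma}\label{lem:curv}
The flows $g_p(t)$ and the capped flows satisfy
\[
|\nabla^l\Rm|\le C_l\,b^{-2-l}\quad (l\ge0),\qquad |\partial_tb^2|\le C.
\]
For $g_p(t)$ the constants are independent of $p$ and $\eps_0$.
\end{lemma}

\begin{proof}
It suffices to bound $b^2|\Rm|$. The bound on $\partial_tb^2$ then follows, and Shi's estimates give the rest.

Suppose there are flows and points at which $b^2|\Rm|$ tends to infinity and is maximal among all earlier times. Rescale so that $|\Rm|=1$ at these points. Then $b\to\infty$ there, and the scaling factors tend to infinity because originally $b\le2L$. By maximality, $|\Rm|\le4$ wherever $b$ is at least half of its value at the base point.

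We have $|\nabla b|\le1$ and $\Box b=O(1/b)$. By parabolic estimates and continuity in time, $b$ has bounded oscillation and bounded Hessian on backward parabolic neighborhoods of any fixed size. Near the starting time we use the bounds on the initial metric for this. So every expression in \eqref{eq:curv} except $a_{ss}/a$ tends to zero.

For capped flows $a\ge b/2$, so the same argument gives $a_{ss}/a\to0$, a contradiction. For $g_p(t)$, (R1) gives a non-flat non-collapsed ancient limit. Since $b_s/b$ and $a/b^2$ tend to zero, the tangent planes of the fibers of $M\to\CP^1$ converge to a parallel distribution, which carries all the curvature. By (R2) and Myers' theorem the rescaled fibers have bounded diameter. This is impossible, since the original fibers have diameter at least $1$.
\end{proof}

In particular, $g_p(t)$ exists as long as $\min b$ stays bounded away from zero.

\section{Ordered regions and regrowth of the bolt}\label{sec:ordered}

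In this section the flow is either some $g_p(t)$ or a capped flow. We show that once it is ordered on the whole arm, it becomes regular at a rate independent of its curvature at that moment.

\subsection{The maximum principle}

\begin{lemma}\label{lem:max}
Let $J$ be a closed interval of orbits in the arm, and let $0\le c\le1$. Suppose that $F\ge c$ on $J$ at time $t_0$, and for $t\in[t_0,t_1]$ at each endpoint of $J$ other than the tip. Then $F\ge c$ on $J\times[t_0,t_1]$.

If $F\ge0$ on a backward parabolic neighborhood of a point where $F=0$, then $w=S=0$ and $Q=1$ on that neighborhood.
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $b^2\cN w\ge4(1-w^2)S$. Together with \eqref{eq:S}, this is a linear system of inequalities for $(w,S)$ with nonnegative off-diagonal coefficients. At a bolt $8S\ge8$, and at a nut $F=1$. This proves the case $c=0$. Once $F\ge0$ we have
\[
\cN w\ge0,\qquad b^2\cL S\ge Q^2(w-8S),
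\]
which gives the general case.

For the last statement, the strong maximum principle shows that $w$ or $S$ vanishes identically. If $S\equiv0$, then $w\equiv0$ by \eqref{eq:S}. If $w\equiv0$, then $S\equiv0$ and $Q\equiv1$ by \eqref{eq:w}.
\end{proof}

\subsection{Ordered flows are almost K\"ahler at small scales}

\begin{lemma}\label{lem:regrow}
Let $J$ run from the tip to an orbit $y$ of the arm. Suppose $F\ge c>0$ on $J\times[t_0,t_1)$ and $b(y,\cdot)\ge c$. There are $K,\gamma,c_1>0$, depending only on $c$ and $k$, such that on $J\times(t_0,t_1)$
\begin{equation}\label{eq:kahler}
1-w\le\Psi:=\Big(\frac{Kb^2}{t-t_0}\Big)^{\gamma}.
\end{equation}
If the tip is a bolt, then $b^2\ge c_1(t-t_0)$ on $J$. For a capped flow, $-\log Q\le\Psi$ on $J$.
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $b^2\cN(1-w)\le-\frac c2(1-w)$. By \eqref{eq:ab} and \eqref{eq:basic},
\[
\cN b^2=-8+4Q^2-4b_s^2-4w(a_s-2Q^2w)\ge-C.
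\]
Hence for $\gamma<1$ we have $\cN\Psi\ge-\gamma\big(Cb^{-2}+(t-t_0)^{-1}\big)\Psi$.

Choose $K\ge1$ with $Kc^2>2$, so that $\Psi>1$ on $y$. The strict inequality $1-w<\Psi$ holds for $t$ near $t_0$. It also holds in a punctured neighborhood of a nut, where $1-w=O(b^2)$. At a first point of equality we have $\Psi\le1$, so $t-t_0\ge b^2$ and $b^2\cN\Psi\ge-\gamma(C+1)\Psi$. This is a contradiction if $\gamma(C+1)<c/2$, and \eqref{eq:kahler} follows.

For a capped flow, $\ell=-\log Q$ takes values in $[0,\log2]$ and satisfies $b^2\Box\ell\le-4\ell$. The same argument applies to $\ell$.

Finally let the tip be a bolt. By \eqref{eq:kahler} there is $c_1\in(0,1)$ such that $w\ge\frac34$ whenever $b^2\le c_1(t-t_0)$. Since $k\ge3$, \eqref{eq:bolt} then gives $\frac{d}{dt}b^2\ge1$ at the tip. So $b^2\ge c_1(t-t_0)$ at the tip, and hence on $J$.
\end{proof}

\subsection{Uniform smoothing}
In the next statement $\eps_0$ is fixed.

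\begin{proposition}\label{prop:smooth}
Suppose the flow is ordered on the whole arm at a time $t_0\le\frac32$. Then it exists up to time $2$ and stays ordered on the arm. For every $\sigma>0$,
\[
|\Rm|\le C(\sigma)\qquad\text{for } t_0+\sigma\le t\le2,
\]
where $C(\sigma)$ does not depend on the flow or on $t_0$.
\end{proposition}

\begin{proof}
The flow stays ordered by Lemma \ref{lem:max} and \eqref{eq:bulb}. It is enough to prove the curvature bound on the interval of existence, since that bound allows us to extend the flow.

\emph{Step 1: $F\ge c(\sigma)>0$ on the arm for $t\ge t_0+\sigma$.}
Suppose not. By Lemma \ref{lem:max}, there is then a sequence of flows for which the minimum of $F$ over the arm at time $t_0+\sigma'$ tends to zero for every $\sigma'\in(0,\sigma]$.

Fix $\sigma'$, take an orbit where the minimum is attained, and rescale so that $b=1$ there. By Lemma \ref{lem:curv}, a subsequence converges smoothly on a backward parabolic neighborhood. No collapsing occurs, by (R1) or because $Q\ge\frac12$. By Lemma \ref{lem:max}, the limit has $w=S=0$ and $a=b=1$ near this orbit in the final time slice.

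Repeating the argument along the slice shows that it is cylindrical as far as it extends. It cannot reach $x_*$, where $F\ge\frac14$, a bolt, where $S>0$, or a nut, where $b=0$. So it is a complete cylinder. As $\mathcal J$ is scale invariant, $\mathcal J(t_0+\sigma')\to\infty$. This holds for every $\sigma'$, so Fatou's lemma gives $\int\mathcal J\,dt\to\infty$. That contradicts \eqref{eq:area}.

\emph{Step 2: bolts.} Apply Lemma \ref{lem:regrow} on the arm, starting at time $t_0+\sigma/4$. It bounds $b$ below for $t\ge t_0+\sigma$, and Lemma \ref{lem:curv} then bounds the curvature.

\emph{Step 3: nuts.} If the bound fails, choose points at which $(t-t_0-\sigma/2)|\Rm|$ tends to infinity and is maximal among earlier times. Rescale so that $|\Rm|=1$ there. By Lemma \ref{lem:curv}, the rescaled value of $b$ at these points is bounded. Step 1 gives $b_s\ge c/2$ on the arm, so the nut is at bounded distance and there is a smooth non-flat limit. On bounded sets the unrescaled $b$ tends to zero. Lemma \ref{lem:regrow}, applied from time $t_0+\sigma/4$, gives $w\equiv Q\equiv1$ in the limit. Then $a=b=s$ and the limit is flat, a contradiction.
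\end{proof}

\section{Construction of the singularity}\label{sec:sing}

On the shrinking cylinder we have $a^2=b^2=4|t|$ for $t<0$. We look for a flow whose deviation from the cylinder is governed by the caloric polynomial $z^3+6zt$. The only obstruction is the linear function $z$, which grows relative to the cubic at smaller scales. We remove it by choosing $p$.

\subsection{A global differential inequality}
The next inequality holds on all of $M$, including the caps, where the curvature may be much larger than on the neck.

\begin{lemma}\label{lem:global}
There is $C_0=C_0(k)$ such that, for any $T_0$, the vector $U=(a^2,b^2)-4(T_0-t)(1,1)$ satisfies
\[
\Box|U|^2\le\frac{2C_0}{T_0-t}\,|U|^2\qquad\text{for } t<T_0 .
\]
\end{lemma}

\begin{proof}
Write $\tau=T_0-t$. By \eqref{eq:ab},
\begin{equation}\label{eq:U}
\Box U_1=4(1-Q^4)-4a_s^2,\qquad \Box U_2=-4(1-Q^2)-4b_s^2 .
\end{equation}
Where $|U|\ge2\tau$, \eqref{eq:basic} gives $|\Box U|\le C\le C|U|/\tau$. Elsewhere $a^2,b^2\ge2\tau$, and
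\[
1-Q^2=\frac{U_2-U_1}{b^2},\qquad a_s^2=\frac{a_s}{2a}\,\partial_sU_1,\qquad b_s^2=\frac{b_s}{2b}\,\partial_sU_2 .
\]
So $|\Box U|\le C(|U|/\tau+|\nabla U|/\sqrt\tau)$ everywhere. Now use $\Box|U|^2=2U\cdot\Box U-2|\nabla U|^2$.
\end{proof}

\subsection{Improvement of the cubic profile}
Fix an integer $N\ge2C_0+9$. The small constant $\theta$ will be chosen below, and $\delta:=\theta^2$.

\begin{definition}
Given an orbit $x$ in the arm and a time $t$, put $\tau=b^2(x,t)/4$ and $z=(s-s(x))/\sqrt\tau$, with $s$ measured at time $t$. The flow is in the \emph{state} $(x,t,\eps,\lambda)$ if, at time $t$,
\begin{equation}\label{eq:state}
\tau^{-1}(a^2,b^2)=\Big(4+\eps\big(z^3+(\lambda-6)z\big)\Big)(1,1)+\eps E,
\end{equation}
where $|E|\le\delta(1+|z|)^N$ on $M$ and $\|E\|_{C^2(\{|z|\le3\})}\le\delta$. The state is \emph{ordered} if $F\ge0$ on the part of the arm where $|z|\ge2$.
\end{definition}

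\begin{proposition}\label{prop:step}
There are $\theta\in(0,\frac1{100})$ and $\eps_*,c,C>0$, depending only on $k$, with the following property. Suppose $g_p(\cdot)$ is in an ordered state $(x,t,\eps,\lambda)$ with
\[
0<\eps\le\eps_*,\qquad |\lambda|\le1,\qquad \tau\le1,\qquad t+\tau\le2 .
\]
Label the orbits by their value of $z$ at time $t$. Then the flow exists up to time $t'=t+(1-\theta)\tau$, and the following hold.
\begin{enumerate}
\item[(a)] Let $\bar t\in[t,t']$. On $\{|z|\le\frac52\}$, both $a^2$ and $b^2$ differ from $4(t+\tau-\bar t)$ by at most $C\eps\tau$. On $\{2\le|z|\le\frac52\}$ we have $F\ge c\eps$. On the part of the arm where $|z|\ge2$ we have $F\ge0$.
\item[(b)] At time $t'$, the function $(b^2)_{ss}$ has exactly one zero $x'$ in $\{|z|\le1\}$, and this zero is simple. Define $\tau',z'$ from $(x',t')$. Define $\eps',\lambda'$ by requiring that the second component of the error in \eqref{eq:state} be $O(z'^4)$. Then the flow is in the state $(x',t',\eps',\lambda')$, and
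\begin{equation}\label{eq:rec}
\Big|\frac{\tau'}\tau-\theta\Big|\le C\eps,\qquad \frac{\sqrt\theta}2\le\frac{\eps'}\eps\le2\sqrt\theta,\qquad \Big|\lambda'-\frac\lambda\theta\Big|\le1 .
\end{equation}
\item[(c)] If $\lambda'\ge-1$, then $F\ge c\eps$ on $\{|z|\le\frac52,\ |z'|\ge2\}$ at time $t'$, so the new state is ordered. If $\lambda=1$, then $F\ge c\eps$ on $\{|z|\le\frac52\}$ at time $t'$, so the whole arm is ordered.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale and shift time so that $\tau=1$ and the state occurs at time $-1$. Then $t'=-\theta$. Put $U=(a^2+4t,b^2+4t)$, where $t$ now denotes the time variable. Constants $C_N$ depend only on $k$ and $N$.

It suffices to verify the conclusions along a subsequence of any sequence of such flows with $\eps\to0$. We may assume that $\lambda$ converges. Until the end of Step 3, all statements refer to the part of $[-1,-\theta]$ on which the flow exists.

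\emph{Step 1: a bound on all of $M$.}
Let $\zeta$ solve $\Box\zeta=0$ with $\zeta=z$ at time $-1$. The Bochner formula gives $|\nabla\zeta|\le1$. Consequently
\[
\Box\big(1+\zeta^2+4N(t+1)\big)^N\ge0 .
\]
By Lemma \ref{lem:global}, $|t|^{2C_0}|U|^2$ is a subsolution of the heat equation. Comparing these two functions gives $|U|\le C_N\eps|t|^{-C_0}(1+|\zeta|)^N$. So, as long as $|\zeta(x,t)|\le1$,
\begin{equation}\label{eq:tail}
|U|\le C_N\,\eps\,|t|^{-C_0}\big(1+|s-s(x)|\big)^N\qquad\text{on } M,
\end{equation}
with $s$ measured at time $t$.

While \eqref{eq:tail} holds, $a^2$ and $b^2$ tend to $4|t|$ at bounded distance from $x$. By Lemma \ref{lem:curv}, the flows converge smoothly there to the cylinder $dz^2+4|t|g_{S^3}$. Hence $\zeta$ converges to the solution $z$ of the heat equation on the cylinder. In particular $\zeta(x,t)\to0$, so \eqref{eq:tail} holds throughout when $\eps$ is small. This gives the first assertion of (a).

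\emph{Step 2: linearization.}
By \eqref{eq:U}, \eqref{eq:tail} and linear parabolic estimates, a subsequence of $U/\eps$ converges to a limit $\widehat U$. The convergence is locally smooth for $t>-1$, and in $C^1$ on $\{|z|\le\frac52\}$ up to $t=-1$. The limit has polynomial growth and solves
\[
(\partial_t-\partial_z^2)\widehat U_1=\frac{2e}{|t|},\qquad (\partial_t-\partial_z^2)\widehat U_2=-\frac{e}{|t|},\qquad e:=\widehat U_2-\widehat U_1 .
\]
Its initial value is the weak limit of the initial values given by \eqref{eq:state}. The functions $\widehat U_1+2\widehat U_2$ and $e/|t|^3$ solve the heat equation. Therefore
\begin{equation}\label{eq:lin}
\widehat U_2=z^3+6zt+\lambda z+f,
\end{equation}
where $f$ and $e/|t|^3$ have norm at most $C_N\delta$ in $C^1(\{|z|\le\frac52\})$ for all $t$, and in $C^4(\{|z|\le3\})$ for $t\ge-\frac12$. From the definitions of $w$ and $S$,
\begin{equation}\label{eq:wS}
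\frac w\eps\longrightarrow\frac{\partial_z\widehat U_2}{4\sqrt{|t|}},\qquad
\frac S\eps\longrightarrow\frac{\partial_z\widehat U_2-2e_z}{8\sqrt{|t|}}-\frac{e}{2|t|}.
\end{equation}

\emph{Step 3: existence up to time $-\theta$.}
For $2\le|z|\le\frac52$ we have $\partial_z\widehat U_2\ge12-6-1-C_N\delta\ge4$. So $F\ge c\eps$ there by \eqref{eq:wS}. Lemma \ref{lem:max} and \eqref{eq:bulb} now give $F\ge0$ on both components of the part of the arm where $|z|\ge2$.

Consider one flow of the sequence. The function $b$ is bounded below on $\{|z|\le2\}$, and hence also to the right of this set. On $\{z\le-2\}$, Lemma \ref{lem:max} shows that $F$ becomes positive immediately and then stays above a positive constant. By Lemma \ref{lem:regrow}, $b$ stays bounded away from zero there too. So the flow exists up to time $-\theta$, and (a) is proved.

\emph{Step 4: the new state.}
Let $\varphi=\widehat U_2(\cdot,-\theta)$. By \eqref{eq:lin}, $\varphi''$ has exactly one zero $z_0$ in $[-1,1]$, and
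\[
z_0=O(\delta),\qquad \beta:=\tfrac16\varphi'''(z_0)=1+O(\delta),\qquad \varphi'(z_0)=\lambda-6\theta+O(\delta),
\]
with constants $C_N$. Also $|\varphi''''|\le C_N\delta$ on $[-3,3]$. This gives the orbit $x'$. In the limit, $z'=(z-z_0)/\sqrt\theta$ and
\[
\frac{\eps'}\eps=\beta\sqrt\theta,\qquad \lambda'=6+\frac{\varphi'(z_0)}{\beta\theta}=\frac\lambda\theta+O(\theta).
\]
Together with \eqref{eq:tail}, this proves \eqref{eq:rec}.

Let $E'$ be the new error, and let $d$ be the signed distance from $x'$ at time $-\theta$. For $|d|\le1$, the limit of $E'_2$ is the fourth-order Taylor remainder of $\varphi$ at $z_0$, divided by $\beta\theta^{3/2}$. The limit of $E_2'-E'_1$ is $e/(\beta\theta^{3/2})$. So in the limit
\[
|E'|\le C_N\delta\sqrt\theta\,(1+|z'|)^4\quad\text{for }|d|\le1,\qquad \|E'\|_{C^2(\{|z'|\le3\})}\le C_N\delta\sqrt\theta .
\]
For $|d|\ge1$ we use \eqref{eq:tail} directly. The new cubic contributes at most $C_N\eps|d|^3$, so
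\[
|E'|\le C_N\theta^{-C_0-3/2}|d|^N\le C_N\theta^{N/2-C_0-3/2}|z'|^N\le C_N\theta^3|z'|^N .
\]
Choose $\theta$ so small that $C_N\sqrt\theta\le\frac12$. Since $\delta=\theta^2$, this proves (b).

\emph{Step 5: the new state is ordered.}
If $\lambda'\ge-1$, then for $|z|\le\frac52$
\[
\varphi'(z)\ge(3\beta-C_N\delta)(z-z_0)^2-7\beta\theta .
\]
The right side is at least $4\theta$ when $|z-z_0|\ge2\sqrt\theta$. If $\lambda=1$, then $\varphi'\ge1-6\theta-C_N\delta\ge\frac12$ on all of $\{|z|\le\frac52\}$. Since $e$ and $e_z$ are $O(\delta\theta^3)$, both assertions in (c) follow from \eqref{eq:wS}.
\end{proof}

\subsection{Choice of the parameter}
Fix $\eps_0\le\eps_*$ small. At time $0$, the flow $g_p$ is in an ordered state with $\tau_0=1$, amplitude $\eps_0$ and $\lambda_0=p$. Indeed, the error vanishes for $|z|\le\eps_0^{-1/4}$. Beyond this, $|E|\le C\eps_0^{-1}z^2+C|z|^3\le\delta|z|^N$.

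As long as $|\lambda_j|\le1$, Proposition \ref{prop:step} produces from the state $(x_j,t_j,\eps_j,\lambda_j)$ a next state, which depends continuously on $p$. Let $\tau_j,z_j$ be the scale and coordinate of the $j$-th state, and put $T_j=t_j+\tau_j$. By \eqref{eq:rec},
\begin{equation}\label{eq:scales}
\tau_{j+1}\le2\theta\tau_j,\qquad \eps_{j+1}\le\tfrac12\eps_j,\qquad \eps_j\ge\eps_0\tau_j,\qquad |T_i-T_j|\le C\eps_j\tau_j\quad(i\ge j).
\end{equation}
In particular $T_j\le\frac32$ if $\eps_0$ is small.

\begin{theorem}\label{thm:sing}
There are parameters $p_i\to p_\infty$ such that the following hold.
\begin{enumerate}
\item[(i)] The flow $g(t):=g_{p_\infty}(t)$ is in an ordered state with $|\lambda_j|\le1$ for every $j$. It becomes singular at $T=\lim t_j\le\frac32$.
\item[(ii)] The flow $g_{p_i}(t)$ is in an ordered state with $|\lambda_j|\le1$ for $j\le i$. It is ordered on the whole arm at time $t_{i+1}(p_i)$, and $t_{i+1}(p_i)\to T$.
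\item[(iii)] As $t\nearrow T$, the function $b$ of $g(t)$ converges uniformly to a function $b_T$, which vanishes on the bolts and is nondecreasing along the arm. The metrics converge smoothly on $\Omega:=\{b_T>0\}\cong(0,1)\times S^3/\Z_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct nested intervals $I_j=[q_j,p_j]$ on which the $j$-th state is ordered, with
\[
|\lambda_j|\le1,\qquad \lambda_j(q_j)=-1,\qquad \lambda_j(p_j)=1 .
\]
Start with $I_0=[-1,1]$. By \eqref{eq:rec}, the continuous function $\lambda_{j+1}$ on $I_j$ is less than $-1$ at $q_j$ and greater than $1$ at $p_j$. Let $p_{j+1}$ be the first point where it equals $1$, and let $q_{j+1}$ be the last earlier point where it equals $-1$. The new states are ordered by Proposition \ref{prop:step}(c).

Let $p_\infty=\lim p_j$, which lies in every $I_j$. Since $b^2(x_j,t_j)=4\tau_j\to0$, we obtain (i). The first two assertions of (ii) follow from $p_i\in I_i$ and $\lambda_i(p_i)=1$. For fixed $j$ we have $t_j(p_i)\to t_j(p_\infty)$, and $0\le t_{i+1}(p_i)-t_j(p_i)\le2(2\theta)^j$. Hence $t_{i+1}(p_i)\to T$.

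The uniform convergence in (iii) follows from $|\partial_tb^2|\le C$. At time $t_j$ we have $b^2\le C\tau_j$ on $\{z_j\le2\}$, and $b$ is nondecreasing on the rest of the arm. This gives the properties of $b_T$. Lemma \ref{lem:curv} gives smooth convergence on $\Omega$.
\end{proof}

From now on $g_0=g(0)$ denotes the metric with parameter $p_\infty$.

\section{The two continuations}\label{sec:cont}

By Proposition \ref{prop:smooth}, the flows $g_i^+(t):=g_{p_i}(t)$ are smooth on $[0,2]$. We now construct the flows with surgery, and then prove a length estimate for both families.

\subsection{Surgery}
Fix a standard cap, given by a smooth concave function $r_0$ on an interval $[z_-,\infty)$ with
\[
r_0=\sin(z-z_-)\ \text{ near } z_-,\qquad r_0'>0\ \text{ on }[z_-,\tfrac52),\qquad r_0\equiv2\ \text{ on }[\tfrac52,\infty).
\]
The metric $dz^2+r_0^2g_{S^3}$ has $R\ge c>0$. Concavity gives $r_0'\ge c(2-r_0)$.

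Take $g(t_i)$, rescaled so that $\tau_i=1$, and write $z=z_i$. Let $\chi_1$ be a cutoff function that rises from $0$ to $1$ on $[2,\frac94]$, and let $\chi_2$ do so on $[\frac52,3]$. Replace the region $\{z\le3\}$ by $[z_-,3]$ with
\[
\tilde b=r_0+\chi_1(b-2),\qquad \tilde a=\tilde b+\chi_2(a-b).
\]
Do the same on the right half and undo the rescaling. Let $g_i^-(t)$, $t\ge t_i$, be the resulting Ricci flow on $S^4/\Z_k$, and set $g_i^-(t)=g(t)$ for $t<t_i$. By \eqref{eq:state} and Lemma \ref{lem:curv}, the rescaled necks converge smoothly to the round cylinder as $i\to\infty$.

\begin{lemma}\label{lem:surgery}
For large $i$, the flows $g_i^-(t)$, $t\ge t_i$, are capped flows, ordered on the whole arm. They satisfy $R\ge\min R(g_0)$ and $\nu\ge-C$.
\end{lemma}

\begin{proof}
On $[z_-,3]$, the functions $\tilde a$ and $\tilde b$ differ from $r_0$ by $O(\eps_i)$ in $C^2$. They equal $r_0$ for $z\le2$, and all their derivatives are bounded. This gives \eqref{eq:basic}, the bounds on the curvature and on $\int a\,ds$, and $R\ge c/\tau_i$ on the cap.

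By \eqref{eq:state}, on $[2,3]$ we have $b_z\ge\eps_i$ and $a-b=O(\delta\eps_i)$ in $C^1$. On $[2,\frac94]$ we have $r_0'\ge c$. It follows that
\begin{equation}\label{eq:capF}
F\ge c\,(\eps_i+2-r_0)\qquad\text{on }[z_-,3].
\end{equation}
The rest of the arm is ordered because the $i$-th state is.

Next, $\log Q$ is a supersolution of the heat equation. It vanishes initially between the two necks, and is $O(\eps_j)$ on $\{|z_j|\le\frac52\}\times[t_j,t_{j+1}]$. By induction on $j$, we have $Q\ge\frac12$ between the two necks. So $g_i^-$ is a capped flow.

Finally, $g(t_i)$ satisfies the Sobolev inequality in (R4) with a uniform constant. So do functions supported on the part $\{z\le4\}$ of the cap. Split a test function with a cutoff whose gradient is supported in $\{3\le z\le4\}$. There the squared gradient is at most $C/\tau_i\le CR$. Hence the new metric satisfies a uniform Sobolev inequality, and (R4) gives $\nu\ge-C$.
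\end{proof}

By Proposition \ref{prop:smooth}, the flows $g_i^-$ exist up to time $2$ with no further surgery.

\subsection{The thin part is short}
Let $H=a_s/a+2b_s/b$ be the mean curvature of the orbits, and put
\[
\rho=(ab^2)^{2/3},\qquad h=\sqrt\rho\,H .
\]
For either flow $g_i^\pm$, let $D(t)$ be the part of the arm on which we have shown it to be ordered. For $t_j\le t<t_{j+1}$ this is the part where $|z_j|\ge2$. It is the whole arm from time $t_{i+1}$ on for $g_i^+$, and from time $t_i$ on for $g_i^-$.

\begin{lemma}\label{lem:length}
There is $C$, independent of $i$, such that for $t_1\le t\le2$ and $0<\omega\le1$ the set $D(t)\cap\{\rho\le\omega\}$ has radial length at most $C\omega^{1/8}$.
\end{lemma}

\begin{proof}
Set $v=\rho-4(T_i-t)$ and $V=\big(v^2+(T_i-t)_+^4\big)^{1/2}$. Both $\rho$ and $V$ are bounded, and $\rho\le CV^{1/2}$. We claim that for a large $K$, independent of $i$,
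\begin{equation}\label{eq:barrier}
\frac1H<\Phi:=K\big(\rho^{7/8}V^{-3/4}+\rho^{1/2}\big)\qquad\text{on } D(t)\text{, away from the tip}.
\end{equation}

\emph{Step 1: boundary values.}
Inequality \eqref{eq:barrier} holds wherever $h>1/K$. This covers the orbit $x_*$ and a neighborhood of the tip. It also covers the set $D(t_1)$, on which $F>0$ uniformly for $p\in I_1$ by Lemma \ref{lem:max} and compactness. By \eqref{eq:capF} it covers the part of the surgery cap where $\rho\le\tau_i$.

The rest of the parabolic boundary consists of the orbits $|z_j|=2$, the sets added to $D$ at the times $t_{j+1}$, and the rest of the surgery cap, for which we take $j=i$. By Proposition \ref{prop:step}, \eqref{eq:scales} and \eqref{eq:capF}, at these points
\[
c\tau_j\le\rho\le C\tau_j,\qquad h\ge c\tau_j,\qquad V\le C\tau_jh .
\]
So $H^{-1}\rho^{-7/8}V^{3/4}\le C\tau_j^{3/8}h^{-1/4}\le C$ there, and \eqref{eq:barrier} holds for large $K$.

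\emph{Step 2: interior points.}
Suppose $1/H=\Phi$ for the first time at an interior point. There
\[
h\le K^{-1},\qquad \frac{h\rho}V\le K^{-1}\rho^{5/8}V^{-1/4}\le CK^{-1}.
\]
Since $F\ge0$, we also have $1-Q^2\le a_s/2\le h/2$. Write $o(1)$ for terms that tend to zero as $K\to\infty$. By \eqref{eq:H} and \eqref{eq:rho} in the Appendix,
\[
\Box H\ge\frac{4-o(1)}\rho\,H,\qquad \Box\rho=-4+O(h^2),\qquad \Box v=O(h^2),\qquad |\nabla\rho|^2=|\nabla v|^2=\tfrac49h^2\rho .
\]
The first of these gives $\Box(1/H)\le-(4-o(1))/(\rho H)$.

In $\Box\Phi$, the terms that contain $\Box v$ or a gradient are bounded by $C\big(h^2+(h\rho/V)^2\big)\Phi/\rho$. The time derivative of $(T_i-t)_+^4$ contributes a nonnegative term. Hence
\[
\Box\Phi\ge-\big(\tfrac72+o(1)\big)\Phi/\rho .
\]
Thus $\Box(\Phi-1/H)>0$ at a first zero of $\Phi-1/H$, which is impossible. This proves \eqref{eq:barrier}.

\emph{Step 3: integration.}
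On each of the at most two components of $D(t)$ we have $ds=\frac32\,d\rho/(\rho H)$. So the length is at most
\[
CK\int_0^\omega\Big(\rho^{-1/8}\,|\rho-4(T_i-t)|^{-3/4}+\rho^{-1/2}\Big)\,d\rho\le C\omega^{1/8}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorems A and B]
\emph{Step 1: the limits for $t>T$.}
Both families $g_i^\pm$ become ordered on the whole arm at times tending to $T$. By Proposition \ref{prop:smooth}, their curvature is uniformly bounded on $[T+\sigma,2]$ for each $\sigma>0$ and large $i$. Their diameters are bounded, by Lemma \ref{lem:length} on the thin part and by the bound on $\int a\,ds$ elsewhere.

Parametrize the orbits proportionally to arclength at time $2$. By Shi's estimates, a subsequence of the coefficients of \eqref{eq:ansatz} converges smoothly for $t\in(T,2]$, and the closing conditions pass to the limit. The limiting $a$ and $b$ are positive in the interior, because they are nondecreasing along the arm and the curvature is bounded. For $g_i^+$, the function $b$ stays bounded below on the bolts by Step 2 of Proposition \ref{prop:smooth}. We obtain smooth Ricci flows $g^+(t)$ on $M$ and $g^-(t)$ on $S^4/\Z_k$.

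Since $p_i\to p_\infty$, the flows $g_i^+(t)$ converge smoothly to $g(t)$ for $t<T$. This proves Theorem B. The lower bounds for $R$ and $\nu$ hold uniformly for $g_i^+$ by the maximum principle and (R4), and for $g_i^-$ by Lemma \ref{lem:surgery}. They pass to the limit, which gives Theorem A(iii).

\emph{Step 2: smooth convergence on $\Omega$.}
Let $\Omega'\subset\Omega$ be compact. For large $i$, it is not affected by the surgery. By the convergence for $t<T$ and the bound $|\partial_tb^2|\le C$, there is $c>0$ such that $b\ge c$ on $\Omega'\times[0,T+c]$ for both families. By Lemma \ref{lem:curv} and Step 1, the curvature and its derivatives are uniformly bounded on $\Omega'\times[0,2]$.

So, along a further subsequence, $g_i^\pm$ converges on $\Omega\times[0,2]$ in the original coordinates. The limit is a smooth Ricci flow that equals $g(t)$ for $t\le T$. Signed distance from the equator at time $2$ identifies it with the restriction of $g^\pm$ to an open set. Hence $g^\pm(t)\to g(T)$ smoothly on $\Omega$ as $t\searrow T$.

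\emph{Step 3: Gromov--Hausdorff convergence.}
Given a small $\omega>0$, choose an orbit $y\in\Omega$ in the arm with $b_T(y)^2=\omega/2$. Let $t$ be close to $T$, and consider $g(t)$ if $t<T$, or $g^\pm(t)$ if $t>T$.

Between the tip and $y$ we have $\rho\le b^2\le\omega$. This is because $b$ is nondecreasing there, except on the set $\{|z_j|<2\}$ when $t_j\le t<t_{j+1}$. On that set $b^2\le C\tau_j$, and its length is at most $C\sqrt{\tau_j}$. By Lemma \ref{lem:length}, the region between the tip and $y$ therefore has diameter at most $C\omega^{1/8}$.

Between $y$ and its mirror image, the metrics converge smoothly to $g(T)$. Now let $\omega\to0$. It follows that the completion $X$ of $(\Omega,g(T))$ adds one point at each end, so it is homeomorphic to $S^4/\Z_k$. It also follows that $g(t)$ and $g^\pm(t)$ converge to $X$, and that the bolts $\Sigma_\pm$ of $g(t)$ converge to the two added points. This proves Theorem A(i) and (ii).
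\end{proof}

\section{Appendix}

\begin{proof}[Derivation of the evolution equations]
Put $A=a_s/a$, $B=b_s/b$ and $G=a/b^2$. On functions of the orbit, $\Delta=\partial_s^2+(A+2B)\partial_s$. The Ricci flow of \eqref{eq:ansatz} is \cite{IKS,A2,FT1}
\[
\Box\log a=-2G^2,\qquad \Box\log b=2G^2-\frac4{b^2},\qquad \partial_t\,ds=\Big(\frac{a_{ss}}a+2\frac{b_{ss}}b\Big)ds .
\]
This gives \eqref{eq:ab}. At a bolt $\Delta b^2=2(b^2)_{ss}=4kw$, which gives \eqref{eq:bolt}.

The Bochner formula reads $\Box(\phi_s)=(\Box\phi)_s-(A^2+2B^2)\phi_s$. Since $G_s=(A-2B)G$,
\begin{align*}
\Box A&=-4G^2(A-2B)-(A^2+2B^2)A,\\
\Box B&=4G^2(A-2B)+8b^{-2}B-(A^2+2B^2)B .
\end{align*}
Applying the product rule to $a_s=aA$ and $w=B/G$ gives \eqref{eq:as} and \eqref{eq:w}. With $W=Q^2w$ we obtain in the same way
\begin{align*}
b^2\cL Q^2&=8Q^2(1-Q^2)+4W(a_s-W),\\
b^2\cL W&=8W(1-Q^2)+4Q^2a_s-2Q^2(1+w^2)W .
\end{align*}
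In the resulting expression for $b^2\cL S$, the coefficient of $a_s$ is $-2Q^2(2-w)^2$. Substituting $a_s=S+\frac12W+2(1-Q^2)$ gives \eqref{eq:S}.

Next,
\[
\partial_t(a\,ds)=2(a_s+W)_s\,ds-2Q^3(1-w^2)\frac{ds}b .
\]
The function $a_s+W$ vanishes on the equator. It equals $k$ at a bolt and $2$ at a nut. This gives \eqref{eq:area}.

Adding the equations for $A$ and $2B$ gives
\[
\Box H=(4G^2-A^2-2B^2)H+16(1-Q^2)b^{-2}B .
\]
So wherever $A,B\ge0$ and $Q\le1$,
\begin{equation}\label{eq:H}
\Box H\ge\frac{4Q^{8/3}-h^2}{\rho}\,H .
\end{equation}
Finally,
\begin{equation}\label{eq:rho}
\rho_s=\tfrac23\rho H,\qquad \Box\rho=-\tfrac43Q^{2/3}(4-Q^2)-\tfrac49h^2=-4+O\big((1-Q^2)^2+h^2\big).\qedhere
\end{equation}
\end{proof}

\end{document}
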